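\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\title{An Artin--Mumford threefold\\ with good reduction everywhere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\AA{{\mathbb A}}
\def\D{\Delta}
\def\ra{\rightarrow}
\def\Spec{{\rm Spec}}
\def\Br{{\rm Br}}
\def\wt{\widetilde}
\def\ve{\varepsilon}

\begin{document}

\maketitle

Whatever definition one adopts, a smooth complete variety over the field with one element should give, by extension of scalars, an object which is smooth and proper over $\Z$. One also expects its number of points over $\F_q$ to be a polynomial in $q$. Both requirements appear in Soul\'e's article \cite{So}, in 2.1 and 6.4.1. The first is so severe that the usual lists of examples contain only geometrically rational varieties (\cite{Maz}, \cite{Sch}, \cite{BMP}). One may therefore wonder whether the two together single out objects of a combinatorial nature, or at least whether they force rationality.

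We show that they do not, if algebraic spaces are admitted as models. Put $\D=T^2-4$ and consider the threefold
\begin{equation}
\label{eq1}
u^2+Tuv+v^2=(y^2-T\D)(1-T\D^2-\D y).
\end{equation}
Our main result (Theorem~1) is that it has a birational model $X$ which is {\it smooth and proper over} $\Z$, and that every geometric fibre of $X$, characteristic two included, is {\it unirational but not stably rational}. The obstruction is that of Artin and Mumford: the group $H^3(X(\C),\Z)$ contains an element of order two. Thus the L\"uroth problem has a negative answer with good reduction at all primes, in the smallest possible dimension. To our knowledge, no smooth proper algebraic space over $\Z$ with a nontrivial geometric Brauer group has been described before. Counting points detects none of this, since $X$ has exactly $(q+1)^3$ points over every finite field $\F_q$ (Theorem~2).

The construction starts from a conic bundle whose discriminant is the union of two curves. One usually blows up the points where these curves meet. Over $\Z$ this is an obstacle, because by Minkowski's theorem irrational points of intersection must collide modulo some prime. We use a small resolution instead, which stays smooth through such collisions. It exists over $\Z$ as soon as a certain \'etale double cover of the intersection is trivial. Equation (\ref{eq1}) is chosen so that this follows from a polynomial identity.

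The price is that $X$ is an algebraic space and not a scheme (Proposition~4). We have not been able to find a projective example, and that case is left open.

Section~1 recalls earlier work. Section~2 explains the method and collects the facts we use. The conic bundles are defined in Section~3. Section~4 gives criteria for them to have a smooth model and an unramified Brauer class, and Section~5 applies these criteria to (\ref{eq1}). We compute the zeta function in Section~6, and discuss projectivity in the last section.

\section{Some history}

\subsection{ \ } Soul\'e asks which varieties over $\Z$ descend to $\F_1$, and whether the smooth ones have mixed Tate motives (\cite{So}, Questions 1 and 4). His main examples are smooth toric varieties. Connes and Consani \cite{CC} then treated Chevalley groups over $\F_{1^2}$, and L\'opez Pe\~na and Lorscheid \cite{LL} studied varieties which decompose into split tori. All these varieties contain a dense torus, so they are rational.

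In the other direction, van den Bogaart and Edixhoven \cite{BE} proved that a smooth proper Deligne--Mumford stack over $\Z$ with polynomial point count has $\ell$-adic cohomology of Tate type. With rational coefficients, then, the two requirements do have the expected consequence.

\subsection{ \ } The problem of describing what is smooth and proper over $\Z$ goes back to Shafarevich, and is discussed by Mazur in \cite{Maz}. Abrashkin \cite{Ab} and Fontaine \cite{Fo} showed that the generic fibre of such a scheme has $h^{i,j}=0$ for $i\ne j$ and $i+j\le3$. For a threefold the intermediate Jacobian is therefore zero, and cannot be used to prove irrationality. Schr\"oer \cite{Sch} proved that there is no family of Enriques surfaces over $\Z$, even among algebraic spaces. This excludes the most familiar source of torsion in cohomology.

The known constructions are surveyed by Bernasconi, Martin and Patakfalvi \cite{BMP}. They include flag varieties, toric varieties, Hilbert schemes of rational surfaces and some Fano varieties, such as the threefolds $V_{22}$ of \cite{IKTT}. The stacks $\overline{\mathcal M}_{g,n}$ are smooth and proper over $\Z$ and often irrational, but for $g>0$ they have nontrivial stabilizers.

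\subsection{ \ } Artin and Mumford \cite{AM} showed, in characteristic different from two, that a conic bundle with disconnected discriminant can be unirational and have a nontrivial Brauer group. Our proof that a class is unramified follows the valuative argument of Colliot-Th\'el\`ene and Ojanguren \cite{CO}. For fixed $T$, equation (\ref{eq1}) is a Ch\^atelet surface, and our class is of the kind used by Iskovskikh \cite{Is}. Conic bundles in characteristic two with nontrivial Brauer group are studied in \cite{ABBB} and \cite{AA}.

The small resolution of a node is due to Atiyah \cite{At}. It is well known that the small resolutions of a projective nodal threefold may all fail to be projective; see \cite{We}. Our contribution is to make these ingredients work at all primes at once.

\section{Preliminaries}

\subsection{ \ } We start from the following question.

\medskip

\noindent{\bf Question 1.} {\it Let $X$ be an algebraic space, smooth and proper over $\Z$, with unirational fibres and polynomial point count. Is $X_\C$ stably rational?}

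\medskip

Near a point where two components $g=0$ and $h=0$ of its discriminant meet, the conic bundle we shall use has the local equation $\xi_+\xi_-=gh$. We cannot expect the two components to be transversal in every characteristic. The point of the next proposition is that it assumes no transversality.

\subsection{ \ } Let $W$ be a smooth scheme over $\Z$, and let $g$, $h$ be two functions on $W$. Suppose that the differential of $g$ relative to $\Z$ is nonzero at every zero of $g$, and likewise for $h$. Let $Y\subset W\times\AA^2$ be the hypersurface $\xi_+\xi_-=gh$, and let $\Sigma\subset Y$ be defined by $\xi_+=\xi_-=g=h=0$. Define $\wt Y\subset Y\times\PP^1$ by
\begin{equation}
\label{eq2}
\begin{pmatrix}\xi_+&-g\\-h&\xi_-\end{pmatrix}
\begin{pmatrix}\lambda_0\\ \lambda_1\end{pmatrix}=0 .
\end{equation}

\noindent{\bf Proposition 1.} i) {\it The projection $\wt Y\ra Y$ is an isomorphism over $Y-\Sigma$, and the inverse image of $\Sigma$ is $\Sigma\times\PP^1$.}

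\smallskip

\noindent ii) {\it The scheme $\wt Y$ is smooth over $\Z$.}

\medskip

\noindent{\bf Proof.} The matrix in (\ref{eq2}) has determinant zero on $Y$. It vanishes on $\Sigma$. Near any other point one of its entries is a unit, so that its kernel is a line subbundle. This gives i).

On the chart $\lambda_0=1$ we have $\xi_+=\lambda_1g$, and the only remaining equation is $h=\lambda_1\xi_-$. A singular point of a fibre over $\Z$ would satisfy $\lambda_1=\xi_-=0$, $h=0$ and $dh=0$, which is excluded. On the chart $\lambda_1=1$ the remaining equation is $g=\lambda_0\xi_+$, and the same argument applies. \hfill q.e.d.

\subsection{ \ } We need three standard facts on Brauer groups.

\subsubsection{ \ } Let $L/K$ be a separable quadratic extension, with norm $N$. For $p\in K^*$ let $(p)\in\Br(K)$ be the class of the cyclic algebra defined by $L$ and $p$. The map $p\mapsto(p)$ is a homomorphism with kernel $N(L^*)$. The Severi--Brauer variety of this algebra is the conic $N(\xi)=pz^2$. If $F$ is the function field of this conic, the kernel of $\Br(K)\ra\Br(F)$ is generated by $(p)$ (Witt and Amitsur, see \cite{GS}, Theorem 5.4.1). All this holds in any characteristic.

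\subsubsection{ \ } Let $F$ be a finitely generated extension of an algebraically closed field $k$. A class in $\Br(F)$ is {\it unramified} if it comes from $\Br({\mathcal O})$ for every discrete valuation ring ${\mathcal O}\supset k$ with fraction field $F$. A quaternion algebra which splits over the completion of $F$ at ${\mathcal O}$ comes from $\Br({\mathcal O})$, since a maximal order in it becomes a matrix algebra after completion.

By purity \cite{Ce}, an unramified class comes from the Brauer group of any smooth $k$-variety with function field $F$. Moreover $\Br(\PP^n_k)=0$, and a nonzero unramified class stays nonzero and unramified over $F(t)$ (\cite{CS}, Chapter 6). Hence a stably rational field has no nonzero unramified class. This too holds in any characteristic.

\subsubsection{ \ } If $M$ is a smooth projective complex variety with $H^2(M,{\mathcal O}_M)=0$, then $\Br(M)$ is isomorphic to the torsion subgroup of $H^3(M(\C),\Z)$ (\cite{AM}, \cite{CS}).

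\section{Definitions}

\subsection{ \ } Let $B$ be the projective line over $\Z$ with coordinate $T$. Put $\D=T^2-4$ and $a=(T+2)^{-1}$. Then $B$ is covered by the open sets
$$
U=\Spec\,\Z[T],\qquad V=\Spec\,\Z[a,(1-4a)^{-1}],
$$
and $V$ is the complement of the locus $\D=0$. On $U\cap V$ we have
\begin{equation}
\label{eq3}
T=\frac{1-2a}{a},\qquad \D=\frac{1-4a}{a^2}.
\end{equation}

Let $\wt B$ be the projective line with coordinate $w$, and let $\pi:\wt B\ra B$ be the finite flat double cover
$$
T=w+w^{-1}.
$$
We write $N$ and ${\rm Tr}$ for its norm and trace. Over $U$ its algebra is $\Z[T][w]/(w^2-Tw+1)$, and
$$
N(u+vw)=u^2+Tuv+v^2 .
$$
The element $\delta=w-w^{-1}$ satisfies
\begin{equation}
\label{eq4}
N(\delta)=-\D,\qquad {\rm Tr}(\delta(u+vw))=\D v .
\end{equation}
Over $V$ the algebra is generated by $\theta=(1+w)^{-1}$, with $\theta^2-\theta+a=0$. So $\pi$ is \'etale over $V$, and $N(\theta)=a$.

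\subsection{ \ } Let $S\ra B$ be the $\PP^1$-bundle obtained by gluing $U\times\PP^1$, with homogeneous coordinates $(Y_0:Y_1)$, to $V\times\PP^1$, with homogeneous coordinates $(Y_0:Y_1')$, by the rule $Y_1'=a^2Y_1$. We put $y=Y_1/Y_0$ and $\wt S=S\times_B\wt B$. A subscript $U$ or $V$ denotes restriction to that open set of $B$.

\subsection{Definition 1.} An {\it admissible form} is a nonzero polynomial $P\in\Z[T][Y_0,Y_1]$, homogeneous of even degree $2n$ in $Y_0$ and $Y_1$, together with an expression
$$
P=\eta^2+\D\mu ,
$$
where $\eta,\mu\in\Z[T][Y_0,Y_1]$ are homogeneous of degrees $n$ and $2n$.

\bigskip

Let $m$ be the least integer such that $P'=a^mP$, written in terms of $Y_0$ and $Y_1'$, has coefficients regular on $V$. The equations $P=0$ on $S_U$ and $P'=0$ on $S_V$ define a divisor $D(P)$ on $S$. The product of two admissible forms is admissible, with $\eta=\eta_1\eta_2$, and $D(P_1P_2)=D(P_1)+D(P_2)$.

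\subsection{ \ } To an admissible form we attach a conic bundle $C(P)\ra S$. Over $S_U$ it is given by the ternary quadratic form
\begin{equation}
\label{eq5}
Q=u^2+Tuv+v^2+\eta vz+\mu z^2 .
\end{equation}
Over $S_V$ it is given by
\begin{equation}
\label{eq6}
Q'=N(\xi')-P'z^2,\qquad \xi'=u'+v'\theta .
\end{equation}
Here $u,v,u',v'$ have weight $n$, and $z$ has weight $0$, under scaling of the homogeneous coordinates on $S$. If $\xi=u+vw$, it follows from (\ref{eq4}) that
\begin{equation}
\label{eq7}
N(\delta\xi-\eta z)-Pz^2=-\D\,Q .
\end{equation}
Over $U\cap V$ the elements $\delta$ and $\theta$ are units. So the substitution $\xi'=\theta^m(\delta\xi-\eta z)$ is invertible there, and it gives $Q'=-a^m\D\,Q$. The two families of conics therefore glue to a scheme $C(P)$, flat and projective over $S$.

The half-discriminant of $Q$ is $4\mu-\eta^2-T^2\mu=-P$, and that of $Q'$ is a unit times $P'$. Hence $C(P)\ra S$ is smooth outside $D(P)$. By (\ref{eq7}), where $\D$ and $Y_0$ are invertible on $S_U$, it is the conic
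\begin{equation}
\label{eq8}
N(\xi)=pz^2,\qquad p=P(1,y).
\end{equation}

\subsection{Definition 2.} A closed subscheme $Z\subset S$ is {\it split} if it is contained in $S_V$ and the \'etale double cover $\wt S_V\ra S_V$ has a section over $Z$.

\bigskip

We do not require $Z$ to be reduced, or \'etale over $\Z$.

\section{Some properties}

\subsection{ \ } Proposition~1 involves a choice between $\xi_+$ and $\xi_-$, which the cover $\pi$ exchanges. But the choice is needed only along the singular locus.

\medskip

\noindent{\bf Proposition 2.} {\it Let $P$ be an admissible form. Suppose that

\smallskip

\noindent {\rm a)} $C(P)$ is smooth over $\Z$ at every point where $\D=0$;

\smallskip

\noindent {\rm b)} $P'=gh$, where $g$ and $h$ are forms whose zero schemes in $S_V$ are smooth of relative dimension one over $\Z$;

\smallskip

\noindent {\rm c)} the subscheme $Z$ of $S_V$ defined by $g=h=0$ is finite over $\Z$ and split.

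\smallskip

\noindent Let $\Sigma\simeq Z$ be the subscheme of $C(P)$ defined by $\xi'=g=h=0$. Then there exist an algebraic space $X$, smooth and proper of relative dimension three over $\Z$, and a morphism $X\ra C(P)$ which is an isomorphism outside $\Sigma$ and whose fibre over each point of $\Sigma$ is a projective line.}

\medskip

\noindent{\bf Proof.} By c), the inverse image of $Z$ in $\wt S_V$ is the disjoint union of two closed subschemes $Z^+$ and $Z^-$, each isomorphic to $Z$. Put $W=\wt S_V-Z^-$. The morphism $W\ra S$ is \'etale, and
\begin{equation}
\label{eq9}
W\times_SZ\simeq Z .
\end{equation}
The cover $\pi$ becomes trivial over $W$. Thus $N(\xi')=\xi_+\xi_-$ for two independent linear forms $\xi_\pm$, and $C(P)\times_SW$ has the equation $\xi_+\xi_-=ghz^2$. On this scheme the matrix
$$
\begin{pmatrix}\xi_+&-gz\\-hz&\xi_-\end{pmatrix}
$$
defines a map between vector bundles of rank two, with determinant zero. Let $X_W$ be the scheme of lines in its kernel. It is projective over $W$.

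Where $z=0$, one of $\xi_\pm$ is nonzero. Near such a point $X_W$ is isomorphic to $C(P)\times_SW$, and is smooth over $W$. Where $z\ne0$ we are, locally on $W$, in the situation of Proposition~1. Hence $X_W$ is smooth over $\Z$. It is isomorphic to $C(P)\times_SW$ outside the inverse image of $\Sigma$, and it has fibres $\PP^1$ over that inverse image. Since $W\ra S_V$ is surjective, this and a) also show that $C(P)$ is smooth over $\Z$ above $S-Z$.

Now consider the \'etale covering $S'=(S-Z)\amalg W$ of $S$, and the $S'$-scheme
$$
X'=C(P)|_{S-Z}\ \amalg\ X_W .
$$
By (\ref{eq9}), the scheme $S'\times_SS'$ is the union of two open sets: the diagonal, and the part lying over $S-Z$. The two inverse images of $X'$ are equal on the first. On the second, both are identified with the inverse image of $C(P)$. These identifications agree on the overlap. They satisfy the cocycle condition, because $S'\times_SS'\times_SS'$ is in the same way the union of its diagonal and of the part over $S-Z$.

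We have obtained a descent datum, that is, an \'etale equivalence relation on $X'$. Its quotient is an algebraic space $X$ over $C(P)$ with $X\times_SS'=X'$. Properness over $S$ and smoothness over $\Z$ can be checked after the base change $S'\ra S$. The assertion on the fibres follows from (\ref{eq9}). \hfill q.e.d.

\bigskip

For any field $k$, the scheme $C(P)_k$ is flat over $S_k$ with a smooth conic as generic fibre, so it is geometrically integral. The morphism $X_k\ra C(P)_k$ replaces finitely many points by lines. Hence $X_k$ is geometrically connected and birational to $C(P)_k$.

\subsection{ \ } The same splitting condition controls the Brauer group. Let $k$ be an algebraically closed field. We apply 2.3.1 to the separable quadratic extension $L=k(w,y)$ of $K=k(T,y)$.

\medskip

\noindent{\bf Proposition 3.} {\it Let $P_1$ and $P_2$ be admissible forms such that $D(P_1)\cap D(P_2)$ is split. Suppose that the images $p_1$, $p_2$ of $P_1(1,y)$, $P_2(1,y)$ in $K$ are nonzero, and that neither is a norm from $L$. Let $F$ be the function field of $C(P_1P_2)_k$. Then the image $\alpha$ of $(p_1)$ in $\Br(F)$ is unramified and has order two.}

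\medskip

\noindent{\bf Proof.} By (\ref{eq8}) and 2.3.1, the kernel of $\Br(K)\ra\Br(F)$ is generated by $(p_1)+(p_2)$. So $\alpha$ is also the image of $(p_2)$, and it could vanish only if $(p_1)=0$ or $(p_2)=0$. Hence it has order two.

Let ${\mathcal O}\supset k$ be a discrete valuation ring with fraction field $F$. Since $S_k$ is proper, ${\mathcal O}$ dominates the local ring ${\mathcal O}_s$ of some point $s$ of $S_k$.

Suppose first that $s\notin D(P_i)$ for some $i$. Then $C(P_i)$ is a smooth conic over ${\mathcal O}_s$, and its class in $\Br({\mathcal O}_s)$ restricts to $(p_i)$. Therefore $\alpha$ comes from $\Br({\mathcal O})$.

Otherwise $s$ lies in the split subscheme $D(P_1)\cap D(P_2)$. The cover $\wt S\ra S$ is then \'etale above $s$, and has a point over the residue field of $s$. By Hensel's lemma it has a section over the completion of ${\mathcal O}$. So $L$ embeds over $K$ in the completion of $F$, and $\alpha$ vanishes there. By 2.3.2, it again comes from $\Br({\mathcal O})$. \hfill q.e.d.

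\section{An example}

\subsection{ \ } Put $f=T\D=T^3-4T$ and
$$
\Lambda=(1-T\D^2)Y_0-\D Y_1,\qquad P_1=Y_0\,\Lambda,\qquad P_2=Y_1^2-fY_0^2 .
$$
The forms $P_1$ and $P_2$ are admissible, with $\eta_1=Y_0$ and $\eta_2=Y_1$. Since $P_1=Y_0^2-\D Y_0(Y_1+fY_0)$, their product $P$ has
\begin{equation}
\label{eq10}
\eta=Y_0Y_1,\qquad \mu=-TY_0^4-Y_0(Y_1+fY_0)(Y_1^2-fY_0^2).
\end{equation}
By (\ref{eq8}), the conic bundle $C(P)$ is birational to the hypersurface (\ref{eq1}) over every field.

\medskip

\noindent{\bf Theorem 1.} i) {\it The form $P$ satisfies the hypotheses of Proposition~$2$. There is thus an algebraic space $X$, smooth and proper of relative dimension three over $\Z$, whose fibre over any field is geometrically connected and birational to {\rm (\ref{eq1})}.}

\smallskip

\noindent ii) {\it For every field $k$ there is a dominant separable rational map of degree two from $\PP^3_k$ to $X_k$.}

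\smallskip

\noindent iii) {\it For every algebraically closed field $k$, the function field of $X_k$ has an unramified Brauer class of order two. In particular $X_k$ is not stably rational.}

\smallskip

\noindent iv) {\it The group $H^3(X(\C),\Z)$ contains an element of order two.}

\medskip

\noindent{\bf Proof.} We first describe $D(P)$. By (\ref{eq3}), we have $P_1'=Y_0\Lambda'$ and $P'=P_1'P_2'$, where
\begin{align*}
\Lambda'&=a^5\Lambda=\bigl(a^5-(1-2a)(1-4a)^2\bigr)Y_0-a(1-4a)Y_1',\\
P_2'&=a^4P_2=Y_1'^2-a(1-2a)(1-4a)Y_0^2 .
\end{align*}
The two coefficients of $\Lambda$ generate the unit ideal on $U$, and $\Lambda'=-Y_0$ when $a=0$. So $D(P_1)$ is the sum of two sections of $S\ra B$, namely
$$
\sigma_1=\{Y_0=0\}\quad\hbox{and}\quad\sigma_2=\{\Lambda=0\}\cup\{\Lambda'=0\}.
$$
Write $E=D(P_2)$. This curve is disjoint from $\sigma_1$.

\smallskip

{\it Condition} b). We take $g=\Lambda'$ and $h=Y_0P_2'$. Sections are smooth over $\Z$, so it suffices to see that $E$ is smooth over $\Z$ above $V$. Near $a=0$ its equation has nonzero derivative with respect to $a$. Over $U$ it is the curve $y^2=T^3-4T$. This curve is smooth in characteristic different from two. In characteristic two its only singular point has $T=0$, hence $\D=0$, and does not lie above $V$.

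\smallskip

{\it Condition} c). Above $V$ the two sections meet in $Z_\infty=\{a=Y_0=0\}$. This is a copy of $\Spec\,\Z$, and it is split by $\theta=0$. The scheme $Z_0=\sigma_2\cap E$ has no point with $a=0$. Over $U$ the section $\sigma_2$ is $(Y_0:Y_1)=(\D:1-T\D^2)$. Therefore
$$
Z_0\simeq\Spec\,\Z[T]/(R),\qquad R=(1-T\D^2)^2-T\D^3 .
$$
The polynomial $R$ is monic of degree ten, so $Z_0$ is finite over $\Z$. It is congruent to $1$ modulo $T\D$, so both $T$ and $\D$ are units on $Z_0$. In particular $Z_0$ lies above $V$, and $Z=Z_0\amalg Z_\infty$.

Put $\kappa=T\D^2$. Then
\begin{equation}
\label{eq11}
R=(1-\kappa)^2-\kappa(T^2-4)=(1+\kappa)^2-\kappa T^2 .
\end{equation}
In the ring $\Z[T]/(R)$ the element $w=(1+\kappa)/T$ thus satisfies $w^2=\kappa$, and
$$
w^2-Tw+1=\kappa-(1+\kappa)+1=0 .
$$
This is a section of $\wt S\ra S$ over $Z_0$. Hence $Z$ is split.

\smallskip

{\it Condition} a). Let $k$ be an algebraically closed field and let $s\in S(k)$ be a point where $\D=0$. At $s$ we have $T=2e$ with $e=\pm1$, and
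$$
f=0,\qquad u^2+Tuv+v^2=(u+ev)^2,\qquad P=Y_0^2Y_1^2 .
$$
If $Y_0Y_1\ne0$, the morphism $C(P)\ra S$ is smooth above $s$. In the two other cases we use the Jacobian criterion. For this it is enough to know $Q$ modulo the square of the maximal ideal ${\mathfrak m}$ of $s$ in $S_k$.

Suppose that $Y_1=0$ at $s$. Take $Y_0=1$, with coordinates $T$ and $y$. Both $y+f$ and $y^2-f$ lie in ${\mathfrak m}$, so (\ref{eq5}) and (\ref{eq10}) give
\begin{equation}
\label{eq12}
Q\equiv u^2+Tuv+v^2+yvz-Tz^2\pmod{{\mathfrak m}^2}.
\end{equation}
At a singular point above $s$, the derivatives with respect to $y$ and $T$ give $vz=0$ and $uv=z^2$. Hence $z=0$ and $uv=0$. The equation $Q=0$ then gives $u+ev=0$. So $u=v=z=0$, which is impossible.

Suppose that $Y_0=0$ at $s$. Take $Y_1=1$, with coordinates $T$ and $r=Y_0$. Then
\begin{equation}
\label{eq13}
Q\equiv u^2+Tuv+v^2+r(vz-z^2)\pmod{{\mathfrak m}^2}.
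\end{equation}
At a singular point above $s$, the equation $Q=0$ gives $u+ev=0$, and the derivative with respect to $T$ gives $uv=0$. So $u=v=0$. The derivative with respect to $r$ then gives $z=0$, which is again impossible. Neither computation depends on the characteristic. This proves i).

\smallskip

For ii), put $K=k(T,y)$ and $L=k(w,y)$, and let $F$ be the function field of $X_k$. The conic (\ref{eq8}) has an $L$-point on the line $z=0$. So the separable quadratic extension $F\otimes_KL$ of $F$ is of the form $L(t)=k(w,y,t)$.

\smallskip

For iii) we apply Proposition~3. The intersection $D(P_1)\cap D(P_2)=Z_0$ is split. It remains to see that
$$
p_1=1-T\D^2-\D y\quad\hbox{and}\quad p_2=y^2-T\D
$$
are not norms from $L$. They vanish to order one along the integral curves $\sigma_{2,k}$ and $E_k$ respectively. A norm has even order along a curve which is inert in $L$. So it suffices to check that $w^2-Tw+1$ has no root in the function field of either curve. The first field is $k(T)$, where this is clear. The second is $k(T)(\sqrt f)$. Since $f$ has odd degree, this quadratic extension of $k(T)$ has a single place above $T=\infty$, whereas $k(w)$ has two. The two extensions are therefore not isomorphic over $k(T)$. With 2.3.2, this proves iii).

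\smallskip

Finally, $X(\C)$ is a Moishezon manifold. By Moishezon's theorem \cite{Mo}, finitely many blow-ups along points and smooth curves turn it into a smooth projective variety $M$. Each of them adds to $H^3$ the first cohomology group of its centre, which is torsion free. So $X(\C)$ and $M(\C)$ have the same torsion in $H^3$. By ii) we have $H^2(M,{\mathcal O}_M)=0$. By iii) and 2.3.2, the group $\Br(M)$ contains an element of order two. Assertion iv) now follows from 2.3.3. \hfill q.e.d.

\subsection{Remarks.}

\subsubsection{ \ } Dimension three is the smallest possible. By the theorems of L\"uroth and of Castelnuovo and Zariski, a separably unirational curve or surface over an algebraically closed field is rational.

\subsubsection{ \ } The products $X\times\PP^n$ give examples in every relative dimension at least three. The power $X^r$ is also smooth and proper over $\Z$ with unirational fibres, and $H^3(X^r(\C),\Z)$ contains $(\Z/2)^r$. So good reduction everywhere puts no bound, independent of the dimension, on the Artin--Mumford invariant.

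\section{The zeta function}

\subsection{Theorem 2.} i) {\it For every finite field $\F_q$ we have}
$$
\#\,X(\F_q)=(q+1)^3 .
$$

\noindent ii) {\it For every prime $\ell$ and every integer $i$, the Galois modules $H^i(X_{\overline\Q},\Q_\ell)$ and $H^i((\PP^1)^3_{\overline\Q},\Q_\ell)$ are isomorphic.}

\medskip

\noindent{\bf Proof.} For $s\in S(\F_q)$, the conic $C(P)_s$ has $q+1+q\,\ve(s)$ rational points. Here $\ve(s)=1$ for a pair of distinct rational lines, $\ve(s)=-1$ for a pair of conjugate lines, and $\ve(s)=0$ for a smooth conic or a double line. Passing from $C(P)$ to $X$ adds $q$ points above each point of $Z(\F_q)$.

A point of $Z(\F_q)$ lies on exactly two of the curves $\sigma_1$, $\sigma_2$, $E$, and it has $\ve=1$ because $Z$ is split. The only other points lying on two of these curves are those where $\D=Y_0=0$. They have $\ve=0$, by (\ref{eq13}). Since $\#\,S(\F_q)=(q+1)^2$, we get
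\begin{equation}
\label{eq14}
\#\,X(\F_q)=(q+1)^3+q\sum_{\Gamma\in\{\sigma_1,\sigma_2,E\}}\ \sum_{s\in\Gamma(\F_q)}\ve(s).
\end{equation}
We show that each inner sum is zero.

For $t\in B(\F_q)$, let $1+\chi(t)$ be the number of rational points of $\wt B$ above $t$. Both $B$ and $\wt B$ are projective lines, so
$$
\sum_t\chi(t)=0 .
$$
We have $\chi(t)=0$ when $\D(t)=0$. If $s$ is a point of $D(P)$ above a point $t$ of $V$, then $\ve(s)=\chi(t)$ by (\ref{eq6}). It follows that the sums over $\sigma_1$ and $\sigma_2$ vanish.

If $q$ is even, the map $E(\F_q)\ra B(\F_q)$ is bijective, and the point above $T=0$ has $\ve=0$ by (\ref{eq12}). So the sum over $E$ vanishes as well.

If $q$ is odd, let $\psi$ be the quadratic character of $\F_q$, with $\psi(0)=0$. For $t\in\F_q$ we have $\chi(t)=\psi(\D(t))$. When $\D(t)\ne0$, the points of $E$ above $t$ contribute
$$
\bigl(1+\psi(t\D(t))\bigr)\,\chi(t)=\chi(t)+\psi(t).
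$$
When $t=2e$ with $e=\pm1$, there is one point above $t$. By (\ref{eq12}) its conic is $(u+ev)^2=tz^2$, so the contribution is again $\psi(t)=\chi(t)+\psi(t)$. Above $t=\infty$ there is one point, which contributes $\chi(\infty)$. The total is $\sum\chi(t)+\sum\psi(t)=0$. This proves i).

For ii) we use \cite{BE}, Theorem 2.1. It implies the following. Suppose that a smooth proper Deligne--Mumford stack of pure relative dimension over $\Z$ has $\sum_j a_jq^j$ points over $\F_q$ for all $q$. Then the $\ell$-adic cohomology of its geometric generic fibre is $\Q_\ell(-j)^{a_j}$ in degree $2j$, and is zero in odd degree. This applies in particular to algebraic spaces, and so to $X$. \hfill q.e.d.

\subsection{ \ } With the counting polynomial $(q+1)^3$, the formula of \cite{So}, Lemma~1, gives
$$
\zeta_X(s)=s\,(s-1)^3(s-2)^3(s-3),
$$
which is the zeta function over $\F_1$ of the toric variety $(\PP^1)^3$. The value $8$ of the counting polynomial at $q=1$ is the Euler--Poincar\'e characteristic of $X(\C)$.

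Thus $X$ has good reduction everywhere, the point counts of a toric variety, and rational cohomology of Tate type. Yet by Theorem~1 no fibre of $X$ can be decomposed into tori or affine spaces, even after a product with a projective space and a birational modification. The answer to Question~1 is negative.

\section{On projectivity}

\subsection{ \ } The conic bundle $C(P)$ is projective over $\Z$, and each of its fibres has only finitely many singular points. The small resolution destroys projectivity.

\medskip

\noindent{\bf Proposition 4.} {\it No fibre of $X$ is a scheme.}

\medskip

\noindent{\bf Proof.} Suppose that $X_k$ is a scheme. We may take $k$ algebraically closed. Let $\Gamma\subset X_k$ be one of the lines contracted by $X\ra C(P)$. The inverse image $H$ of the hyperplane bundle of $C(P)\ra S$ has degree zero on $\Gamma$, and degree two on the generic fibre of $X_k\ra S_k$. So the square of any line bundle on $X_k$ differs from a power of $H$ by a divisor which does not dominate $S_k$.

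The fibres of $X_k\ra S_k$ have dimension one, so each component of this divisor dominates a curve of $S_k$. The conic over the generic point of any curve is integral. For $\sigma_1$, $\sigma_2$ and $E$ this holds because $w^2-Tw+1$ has no root in their function fields, as we saw in the proof of Theorem~1. Each component is therefore the inverse image of a divisor of $S_k$. It follows that every line bundle has degree zero on $\Gamma$.

On the other hand, choose an affine open set of $X_k$ which meets $\Gamma$. Its complement is a divisor which meets $\Gamma$ without containing it, and so has positive degree on $\Gamma$. This is a contradiction. \hfill q.e.d.

\subsection{ \ } The usual way to restore projectivity is to blow up the contracted lines. Here the centre would be a family of lines over $Z$, and it is not smooth over $\Z$. Indeed, if $Z_0$ were \'etale over $\Z$, Minkowski's theorem would make it a union of ten disjoint sections of the affine line, which is impossible modulo two. The method of this article therefore does not decide the following.

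\medskip

\noindent{\bf Question 2.} {\it Is there a smooth projective scheme over $\Z$ whose complex fibre is unirational and has a nontrivial Brauer group?}

\end{document}
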